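\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\rk}{\operatorname{rk}}

\title{Polynomial Bounds for the Discrete John Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the lattice points of a symmetric convex body in $\R^n$ lie
between a generalized arithmetic progression and its dilate by a factor
polynomial in $n$. This follows from a reduction theorem for lattices, which
also gives polynomial bounds, in place of $n^{O(\log n)}$, for the simultaneous
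reduction of a basis and its dual and for the distortion between two lattices.
\end{abstract}

\section{Introduction}

Let $K\subset\R^n$ be a convex body symmetric about the origin and let
$L\subset \R^n$ be a lattice. By John's theorem \cite{John}, $K$ lies between an
ellipsoid and its dilate by $\sqrt n$. Tao and Vu \cite{TV} proved a discrete
analogue, which is a standard tool in additive combinatorics: the set $K\cap L$
lies between a generalized arithmetic progression and its dilate by
$O(n)^{3n/2}$. Berg and Henk \cite{BH} lowered this factor to $n^{O(\log n)}$.
Later van Hintum and Keevash \cite{HK} showed that $K\cap L$ is contained in a
progression with at most $n^{O(n)}|K\cap L|$ elements. This is the cardinality
bound that a polynomial dilation factor would give, but it does not control the
factor itself.

The factor $n^{O(\log n)}$ comes from an older problem in reduction theory.
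H{\aa}stad and Lagarias \cite{HL} considered bases $b_1,\dots,b_n$ of $L$ that
are short together with the dual basis $b_1^*,\dots,b_n^*$. They found a basis
with $\|b_i\|\,\|b_i^*\|\le \exp(O(n^{1/3}))$ for all $i$, and in 1993 Seysen
\cite{Se} improved the bound to $n^{O(\log n)}$. Seysen's theorem is the main
input in \cite{BH}. It is also behind the estimate of
Bennett--Dadush--Stephens-Davidowitz \cite{BDS} for the distortion between two
lattices. As far as we know, it has remained open in all three settings whether
$n^{O(\log n)}$ can be replaced by a polynomial. We prove that it can.

\subsection{Progressions and reduced bases}

We first define the three quantities in question. Given a basis $b_1,\dots,b_n$
of $L$ and real numbers $N_1,\dots,N_n>0$, put
\begin{equation}\label{gap}
P_t:=\Big\{\sum_{i=1}^n z_ib_i \ \Big|\ z_i\in\Z,\ |z_i|\le tN_i\Big\},
\qquad t>0.
\end{equation}
The set $P_1$ is a symmetric {\em generalized arithmetic progression} and $P_t$
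is its {\em dilate} by $t$. Let $\tau_n$ be the infimum of all $\tau$ with the
following property: for every $K$ and $L$ in $\R^n$, one can choose the $b_i$
and the $N_i$ so that $P_1\subset K\cap L\subset P_\tau$.

The {\em Seysen number} of $L$ is
\[
S(L):=\min_{(b_1,\dots,b_n)}\ \max_{1\le i\le n}\|b_i\|\,\|b_i^*\|,
\]
where the minimum is over all bases of $L$. Here and below, vectors carry the
Euclidean norm and linear maps carry the operator norm.

Finally, let $L$ and $L'$ be lattices of rank $n$. We identify a homomorphism of
lattices with its $\R$-linear extension. The {\em distortion}
$\mathcal D(L,L')$ is the minimum of $\|T\|\,\|T^{-1}\|$ over all group
isomorphisms $T\colon L\to L'$. Let $\lambda_1\le\dots\le\lambda_n$ denote the
successive minima, and put
\[
\mathcal M(L,L'):=\max_i\frac{\lambda_i(L')}{\lambda_i(L)}.
\]
Clearly $\mathcal D(L,L')\ge \mathcal M(L,L')\mathcal M(L',L)$. According to
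\cite{BDS}, this inequality is sharp up to a factor $n^{O(\log n)}$.

\subsection{Reduction to rectangular lattices}

For $\kappa\ge1$ we write $L\sim_\kappa L'$ if there is a group isomorphism
$T\colon L\to L'$ with $\|T\|\le\kappa$ and $\|T^{-1}\|\le \kappa$. A lattice is
{\em rectangular} if it has an orthogonal basis.

\begin{Theorem}\label{t1}
There is an absolute constant $c$ such that every lattice $L$ of rank $n$
satisfies $L\sim_{cn^{61}}R$ for some rectangular lattice $R$.
\end{Theorem}

In terms of matrices, every element of $\mathrm{GL}_n(\R)$ is a product
$ha\gamma$, where $a$ is diagonal, $\gamma\in\mathrm{GL}_n(\Z)$, and
$\|h^{\pm1}\|\le cn^{61}$.

\begin{Corollary}\label{c1}
We have $\tau_n=O(n^{123})$. More precisely, for every $K$ and $L$ there is a
progression \eqref{gap} such that
\[
P_t\subset tK\cap L\subset P_{c^2n^{123}t}\qquad\text{for all } t>0.
\]
\end{Corollary}

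\begin{Corollary}\label{c2}
For all lattices $L$ and $L'$ of rank $n$ we have $S(L)\le c^2n^{122}$ and
\[
\mathcal D(L,L')\le \big(cn^{61}\big)^8\,\mathcal M(L,L')\,\mathcal M(L',L).
\]
\end{Corollary}

Polynomial growth of $\tau_n$ and of $\max_L S(L)$ cannot be avoided (see
Remark~\ref{lower}). We have not tried to optimize the exponents, and we do not
give an efficient algorithm for finding the bases. The proof has two parts, both
modeled on the theory of projective modules (see \cite{Bass}):
\begin{enumerate}\itemsep=0pt
\item
Up to polynomial distortion, every stable lattice of rank at most $n/2-1$ is an
orthogonal summand of every stable lattice of rank $n$. This is a metric
analogue of Serre's splitting theorem.
\item
Iterating the first statement takes about $\log_2 n$ steps, each costing a
polynomial factor. As in Seysen's recursion, the outcome is $n^{O(\log n)}$.
However, two steps already split off a large copy of $\Z^k$. A finite version of
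the Eilenberg swindle uses this summand to carry out all the remaining steps
simultaneously.
\end{enumerate}

\section{Orthogonal summands of stable lattices}

\subsection{Stable lattices}\label{sec:facts}

A lattice $L$ is always regarded inside the Euclidean space $L_\R$ that it
spans. We write $\det L$ for its covolume, $L^*$ for its dual, and $\mu(L)$ for
its covering radius. A sublattice $M\subset L$ is {\em primitive} if
$M=L\cap M_\R$. In that case $L/M$ denotes the orthogonal projection of $L$ to
$M_\R^\perp$, and we have $\det L=\det M\det(L/M)$ and
$(L/M)^*=L^*\cap M_\R^\perp$. The zero lattice has determinant $1$.

All direct sums are orthogonal. The relation $\sim_\kappa$ is symmetric, it is
preserved when both lattices are multiplied by the same scalar, and the
constants multiply under composition. We will rely on the fact that they do not
multiply under direct sums:
\begin{equation}\label{parallel}
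L_j\sim_\kappa L_j'\ \text{ for all } j
\quad\Longrightarrow\quad
\bigoplus_j L_j\ \sim_\kappa\ \bigoplus_j L_j' .
\end{equation}

For $L\ne0$ put
\[
\nu_-(L):=\min_{M\neq 0}\,(\det M)^{1/\rk M},\qquad
\nu_+(L):=\max_{M\neq L}\,(\det L/M)^{1/\rk(L/M)},
\]
where $M$ runs over the primitive sublattices. Allowing non-primitive $M$ does
not change $\nu_-$, so $\lambda_1(L)\ge\nu_-(L)$. By duality,
$\nu_+(L)=1/\nu_-(L^*)$. We call $L$ {\em stable} if $\nu_-(L)=\nu_+(L)=1$; in
the terminology of \cite{Gr} this means semistable of determinant $1$. The dual
of a stable lattice is stable. We will use the following classical facts about a
lattice $L$ of rank $n\ge1$.
\begin{enumerate}\itemsep=0pt
\item
Minkowski's theorem gives $\lambda_1(L)\le\sqrt n\,(\det L)^{1/n}$. Applying it
to the sublattices of $L$ and $L^*$, we get
\begin{equation}\label{mink}
\nu_-(L)\ge \frac{\lambda_1(L)}{\sqrt n},\qquad
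\nu_+(L)\le \frac{\sqrt n}{\lambda_1(L^*)}.
\end{equation}
\item
Banaszczyk's transference theorem \cite{Ban} states that
\begin{equation}\label{transference}
\mu(L)\,\lambda_1(L^*)\le n/2.
\end{equation}
\item
If $M\subset L$ is primitive and $M\ne 0,L$, then
\begin{equation}\label{ext}
\nu_-(L)\ge\min\{\nu_-(M),\nu_-(L/M)\},\qquad
\nu_+(L)\le\max\{\nu_+(M),\nu_+(L/M)\}.
\end{equation}
Indeed, if $N\subset L$ is a sublattice with image $\overline N$ in $L/M$, then
$\det N\ge\det(N\cap M)\det \overline N$. This gives the first inequality, and
the second one is dual to it. In particular, $L$ is stable whenever $M$ and
$L/M$ are. For example, $\Z^n$ is stable.
\item
The canonical filtration of Stuhler \cite{St} and Grayson \cite{Gr} is a chain
of primitive sublattices $0=F_0\subset F_1\subset\dots\subset F_k=L$ such that
$F_i/F_{i-1}=\nu_iS_i$, where the $S_i$ are stable and
$\nu_-(L)=\nu_1<\dots<\nu_k=\nu_+(L)$.
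\end{enumerate}

The space $L_\R$ is the orthogonal sum of the spaces $V_i:=(F_i/F_{i-1})_\R$. If
$T$ acts on each $V_i$ by a scalar $t_i>0$, then $T(L)$ has a filtration with
quotients $t_i\nu_iS_i$. Taking $t_i=1/\nu_i$ and using \eqref{ext}, we obtain
the following lemma.

\begin{Lemma}\label{le:rescale}
If $\kappa^{-1}\le\nu_-(L)$ and $\nu_+(L)\le\kappa$, then $L\sim_\kappa S$ for
some stable lattice $S$.
\end{Lemma}

\subsection{Splitting an extension}

The determinant estimate in the next proof is the usual one for minimal vectors
in a tensor product (see \cite[Chapter~7]{Ki}).

\begin{Lemma}\label{le:hom}
Let $A$ and $B$ be lattices of ranks $a,b\ge1$. For every linear map
$X\colon A_\R\to B_\R$ there is $\phi\in\Hom(A,B)$ such that
\[
\|X-\phi\|\le\frac{ab}{2}\,\frac{\nu_+(B)}{\nu_-(A)}.
\]
\end{Lemma}

\begin{proof}
With the Hilbert--Schmidt norm, $\Hom(A,B)$ is a lattice of rank $ab$. The
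pairing $\operatorname{tr}(f\phi)$ identifies its dual isometrically with
$\Hom(B,A)$. Let $f\in\Hom(B,A)$ have rank $r\ge1$. It induces an isomorphism
$B/\ker f\to f(B)$, so the product of its non-zero singular values is
\[
\frac{\det f(B)}{\det(B/\ker f)}\ge\left(\frac{\nu_-(A)}{\nu_+(B)}\right)^r.
\]
Hence the Hilbert--Schmidt norm of $f$ is at least $\nu_-(A)/\nu_+(B)$. By
\eqref{transference}, the covering radius of $\Hom(A,B)$ is at most
$\tfrac{ab}{2}\nu_+(B)/\nu_-(A)$. The operator norm does not exceed the
Hilbert--Schmidt norm, so the lemma follows.
\end{proof}

\begin{Lemma}\label{le:split}
Let $M\subset L$ be primitive and put $Q=L/M$. Suppose that $M$ and $Q$ have
ranks $m,q\ge1$, and put $n=m+q$.
\begin{enumerate}\itemsep=0pt
\item[{\rm(a)}]
We have $L\sim_\kappa M\oplus Q$ with
$\kappa=1+\tfrac{mq}{2}\,\nu_+(M)/\nu_-(Q)$.
\item[{\rm(b)}]
If $M\sim_\kappa A$ and $Q\sim_\kappa B$ with $A$ and $B$ stable, then
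$L\sim_{\kappa n^2}A\oplus B$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(a) Since $Q$ is free, the projection $L\to Q$ has a section. With respect to
$L_\R=M_\R\oplus Q_\R$, it has the form $y\mapsto(Xy,y)$ for a linear map
$X\colon Q_\R\to M_\R$. Thus
\[
L=\{(x+Xy,y)\mid x\in M,\ y\in Q\}.
\]
This set does not change if we subtract an element of $\Hom(Q,M)$ from $X$. By
Lemma~\ref{le:hom}, we may therefore assume that $\|X\|\le\kappa-1$. The shear
$(x,y)\mapsto(x+Xy,y)$ maps $M\oplus Q$ onto $L$. Both the shear and its inverse
have norm at most $1+\|X\|$.

(b) Let $T_1\colon M\to A$ and $T_2\colon Q\to B$ be the given isomorphisms, and
put $L'=(T_1\oplus T_2)(L)$. Then $L\sim_\kappa L'$, the sublattice
$A\subset L'$ is primitive, and $L'/A=B$. Now apply (a) to $L'$ and note that
$1+mq/2\le n^2$.
\end{proof}

\subsection{Sublattices of least determinant}

We next cut a stable lattice into two stable pieces of prescribed ranks. The
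comparison in rank two used below is familiar from block reduction
(cf.~\cite{GN}).

\begin{Lemma}\label{le:halve}
Let $L$ be a stable lattice of rank $n=m+q$, where $m,q\ge1$. There are stable
lattices $A$ and $B$ of ranks $m$ and $q$ such that $L\sim_{n^3}A\oplus B$.
\end{Lemma}

\begin{proof}
Choose a sublattice $M\subset L$ of rank $m$ with the least possible
determinant. It is primitive. Put
\[
Q=L/M,\qquad \ell=1/\lambda_1(M^*),\qquad \ell'=\lambda_1(Q).
\]
Let $M'\subset M$ be the kernel of a shortest non-zero vector of $M^*$, so that
$\det(M/M')=\ell$. Let $M''\subset L$ be the preimage of the subgroup generated
by a shortest non-zero vector of $Q$. The lattice $E=M''/M'$ has rank $2$ and
determinant $\ell\ell'$.

For $0\ne x\in E$, the preimage of $\Z x$ in $M''$ has rank $m$ and determinant
$\|x\|\det M'$. By the choice of $M$, this is at least $\det M=\ell\det M'$.
Hence $\lambda_1(E)\ge\ell$, and Minkowski's theorem gives
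$\ell^2\le2\ell\ell'$, that is, $\ell\le2\ell'$.

Since $L$ is stable, we have $\nu_-(M)\ge1$ and $\nu_+(Q)\le1$. In particular
$\det M^*\le1$ and $\det Q\le1$, so Minkowski's theorem gives $1/\ell\le\sqrt m$
and $\ell'\le\sqrt q$. Using \eqref{mink}, we get
\[
\nu_+(M)\le\sqrt m\,\ell\le2\sqrt{mq}\le n,\qquad
\nu_-(Q)\ge\frac{\ell'}{\sqrt q}\ge\frac1{2\sqrt{mq}}\ge\frac1n .
\]
By Lemma~\ref{le:rescale}, there are stable lattices $A$ and $B$ with
$M\sim_nA$ and $Q\sim_nB$. It remains to apply Lemma~\ref{le:split}(b).
\end{proof}

\subsection{Exchanging a summand}

Lemma~\ref{le:halve} prescribes only the ranks of the summands. The following
proposition prescribes the smaller summand itself.

\begin{Proposition}\label{pr:summand}
Let $L$ and $C$ be stable lattices of ranks $n$ and $m\ge1$, where
$n\ge2m+2$. There is a stable lattice $D$ such that
$L\sim_{n^{12}}C\oplus D$.
\end{Proposition}

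We need one more lemma, which is proved in Section~\ref{sec:kernel}.

\begin{Lemma}\label{le:kernel}
Let $G$ be a finite Abelian group generated by $m\ge1$ elements, and suppose
that $|G|\le g^m$, where $g\ge2$. Let $B$ be a stable lattice of rank
$q\ge m+2$. There is a surjective homomorphism $\psi\colon B\to G$ whose kernel
$N$ satisfies $\lambda_1(N^*)\ge1/(3g)$.
\end{Lemma}

\begin{proof}[Proof of Proposition~\ref{pr:summand}]
Put $q=n-m$ and $g=m^2+1$, so that $q\ge m+2$ and $2\le g\le n^2/4$. By
Lemma~\ref{le:halve},
\begin{equation}\label{e1}
L\sim_{n^3}A\oplus B,
\end{equation}
where $A$ and $B$ are stable of ranks $m$ and $q$.

Choose a linear isometry $U\colon A_\R\to C_\R$ and apply Lemma~\ref{le:hom} to
$X=(1+m^2/2)U$. We get $\phi\in\Hom(A,C)$ with $\|X-\phi\|\le m^2/2$, so all
singular values of $\phi$ lie in $[1,g]$. Hence $\phi(A)\sim_gA$. Since
$\det A=\det C=1$, the cokernel $G$ of $\phi$ is a finite group of order at most
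$g^m$. It is generated by $m$ elements. Let $\pi\colon C\to G$ be the quotient
map, and let $\psi\colon B\to G$ and $N$ be as in Lemma~\ref{le:kernel}.

The inclusion $N\subset B$ gives $\nu_-(N)\ge1$, while \eqref{mink} gives
$\nu_+(N)\le3g\sqrt q\le n^3$. By Lemma~\ref{le:rescale}, we have
$N\sim_{n^3}D$ for a stable lattice $D$.

As in the proof of Schanuel's lemma, consider the fiber product
\[
W:=\{(x,y)\in C\oplus B\mid\pi(x)=\psi(y)\}.
\]
It is a lattice of rank $n$ in $C_\R\oplus B_\R$. We have
$W\cap C_\R=\phi(A)$, and the projection of $W$ to $B_\R$ is $B$ because $\pi$
is surjective. Similarly, $W\cap B_\R=N$, and the projection of $W$ to $C_\R$ is
$C$ because $\psi$ is surjective. Applying Lemma~\ref{le:split}(b) to each of
these two primitive sublattices, we get
\begin{equation}\label{e2}
W\sim_{n^4}A\oplus B,\qquad W\sim_{n^5}D\oplus C.
\end{equation}
The proposition follows from \eqref{e1} and \eqref{e2}.
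\end{proof}

\subsection{Proof of Lemma \ref{le:kernel}}\label{sec:kernel}

We use an averaging argument of Minkowski--Hlawka type (cf.~\cite{Ro}). Put
$\varepsilon=1/(3g)$ and choose $\psi$ uniformly at random in the finite group
$\Hom(B,G)$. Let $\chi\colon G\to\R/\Z$ be a character of order $t\ge2$. The
values of $\chi\circ\psi$ on a basis of $B$ are independent and uniform in
$t^{-1}\Z/\Z$. Hence $\chi\circ\psi$ is uniformly distributed in the group
\[
\Hom\big(B,t^{-1}\Z/\Z\big)=t^{-1}B^*/B^*,
\]
which has $t^q$ elements. We call $\chi$ {\em bad} if the coset
$\chi\circ\psi$ contains a vector of length less than $\varepsilon$.

Since $B^*$ is stable, $\lambda_1(B^*)\ge1$. If $t\varepsilon\le1$, then $0$ is
the only vector of $B^*$ of length less than $t\varepsilon$. If
$t\varepsilon>1$, then there are at most
$(2t\varepsilon+1)^q\le(3t\varepsilon)^q$ such vectors, because the open balls
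of radius $1/2$ around them are disjoint. In both cases, $\chi$ is bad with
probability at most
\[
t^{-q}+(3\varepsilon)^q=t^{-q}+g^{-q}.
\]
The group $G$ has at most $t^m$ characters of order $t$ and at most $g^m$
characters in total. Therefore the expected number of bad characters is at most
\[
\sum_{t\ge2}t^{m-q}+g^{m-q}\le\Big(\frac{\pi^2}6-1\Big)+\frac14<1 .
\]

Fix $\psi$ for which no character is bad. Then $\chi\circ\psi\ne0$ for all
$\chi\ne0$, so $\psi$ is surjective. Let $0\ne w\in N^*$. The homomorphism
$B\to\R/\Z$ given by pairing with $w$ vanishes on $N$, so it equals
$\chi\circ\psi$ for some character $\chi$. If $\chi=0$, then $w\in B^*$ and
$\|w\|\ge1$. If $\chi\ne0$, then $\|w\|\ge\varepsilon$ because $\chi$ is not
bad. \qed

\section{Polynomial reduction}

We now deduce Theorem~\ref{t1} and its corollaries from
Proposition~\ref{pr:summand}.

\subsection{Stable case}

\begin{Proposition}\label{pr:stable}
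There is an absolute constant $c_0\ge1$ such that every stable lattice $L$ of
rank $n$ satisfies $L\sim_{c_0n^{60}}\Z^n$.
\end{Proposition}

\begin{proof}
A stable lattice of rank $1$ is isometric to $\Z$. Hence, for $n\le3$, at most
two applications of Lemma~\ref{le:halve} give $L\sim_{216}\Z^n$. Suppose that
$n\ge4$ and put $\kappa=n^{12}$.

We construct stable lattices $L_j$ of ranks $n_j$, starting with $L_0=L$. If
$n_j\ge4$, put $m_j=\lfloor n_j/2\rfloor-1$. Proposition~\ref{pr:summand} with
$C=\Z^{m_j}$ gives a stable lattice $L_{j+1}$ such that
\begin{equation}\label{step}
L_j\sim_\kappa\Z^{m_j}\oplus L_{j+1}.
\end{equation}
We have $n_{j+1}-3=\lfloor(n_j-3)/2\rfloor$, and therefore
\[
n_j=3+\big\lfloor 2^{-j}(n-3)\big\rfloor .
\]
Let $J$ be the first index with $n_J=3$, so that $2^{J-1}\le n-3<2^J$. Put
$m_J=3$ and $L_{J+1}=0$. Since $\kappa\ge216$, relation \eqref{step} holds for
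$j=J$ as well.

If $J\le8$, then $n\le258$. Composing the relations \eqref{step}, we get
$L\sim_{\kappa^9}\Z^n$, and $\kappa^9$ is bounded by an absolute constant.

Suppose now that $J\ge9$. Then $32(J-2)\le2^{J-1}\le n-3$, so
\[
\sum_{j=3}^J(2n_j+2)\le\frac{n-3}2+8(J-2)\le\frac34(n-3)\le n-n_2 .
\]
Hence there is an integer $s\ge0$ such that
\begin{equation}\label{room}
n-n_2=s+\sum_{j=3}^J(2n_j+2).
\end{equation}
In particular, $2n_j+2\le n$ for $3\le j\le J$. We apply
Proposition~\ref{pr:summand} again, this time to the stable lattice
$\Z^{2n_j+2}$ with $C=L_j$. It gives lattices $D_j$ such that
\begin{equation}\label{complement}
\Z^{2n_j+2}\sim_\kappa L_j\oplus D_j,\qquad 3\le j\le J .
\end{equation}
We obtain the following chain of relations:
\begin{align*}
L&\ \sim_{\kappa^2}\ \Z^s\oplus L_2\oplus\bigoplus_{j=3}^J\Z^{2n_j+2}\\
 &\ \sim_{\kappa}\ \Z^s\oplus\bigoplus_{j=2}^JL_j\oplus\bigoplus_{j=3}^JD_j\\
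 &\ \sim_{\kappa}\ \Z^s\oplus\bigoplus_{j=2}^J\big(\Z^{m_j}\oplus L_{j+1}\big)
   \oplus\bigoplus_{j=3}^JD_j
   \ =\ \Z^{s+n_2}\oplus\bigoplus_{j=3}^J(L_j\oplus D_j)\\
 &\ \sim_{\kappa}\ \Z^n .
\end{align*}
The first line is \eqref{step} for $j=0$ and $j=1$, combined with \eqref{room}.
The second and the fourth lines use \eqref{complement} for all $3\le j\le J$ at
once, and the third line uses \eqref{step} for all $2\le j\le J$ at once. By
\eqref{parallel}, each of these three lines costs a single factor $\kappa$. The
equality only reorders the summands, using $m_2+\dots+m_J=n_2$ and $L_{J+1}=0$.
The total factor is $\kappa^5=n^{60}$.
\end{proof}

\subsection{General case}

\begin{proof}[Proof of Theorem~\ref{t1}]
We may assume that $n\ge2$. Consider the canonical filtration of $L$, with the
numbers $\nu_i$ and the spaces $V_i$ of Section~\ref{sec:facts}. We round each
$\nu_i$ to a power of $n^2$. Namely, put
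\[
a_i=\Big\lfloor\frac{\log\nu_i}{2\log n}+\frac12\Big\rfloor,\qquad
t_i=\frac{n^{2a_i}}{\nu_i}\in\big[n^{-1},n\big].
\]
Let $T$ act on $V_i$ by $t_i$ and put $L'=T(L)$. Then $L\sim_nL'$, and $L'$ has
a filtration with quotients $n^{2a_i}S_i$.

The sequence $a_i$ is non-decreasing. We merge the consecutive steps that have
the same value of $a_i$. By \eqref{ext}, this gives a chain of primitive
sublattices $0=M_0\subset M_1\subset\dots\subset M_l=L'$ such that
\[
M_j/M_{j-1}=\sigma_jE_j,\qquad \sigma_{j+1}\ge n^2\sigma_j,
\]
where $E_j$ is a stable lattice. Let $r_j$ be the rank of $E_j$.

For $j\ge2$, inequality \eqref{ext} also gives
$\nu_+(M_{j-1})\le\sigma_{j-1}\le\sigma_j/n^2$. By Lemma~\ref{le:split}(a),
\[
M_j\sim_{\kappa_j}M_{j-1}\oplus\sigma_jE_j,\qquad \kappa_j=1+\frac{r_j}{2n}.
\]
Since $\sum_j r_j=n$, we have $\prod_j\kappa_j\le e^{1/2}<2$. Finally, we apply
Proposition~\ref{pr:stable} to each $E_j$ and use \eqref{parallel}:
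\[
L\ \sim_{2n}\ \bigoplus_{j=1}^l\sigma_jE_j\ \sim_{c_0n^{60}}\
\bigoplus_{j=1}^l\sigma_j\Z^{r_j}.
\]
The last lattice is rectangular, so the theorem holds with $c=2c_0$.
\end{proof}

\subsection{Progressions, dual bases, and distortion}

Put $\kappa=cn^{61}$. Let $T\colon R\to L$ be an isomorphism given by
Theorem~\ref{t1}. Write $R=\bigoplus_i\Z\rho_ie_i$, where the $e_i$ are
orthonormal and $0<\rho_1\le\dots\le\rho_n$. The vectors $b_i:=T(\rho_ie_i)$
form a basis of $L$. Its dual basis is $b_i^*=(T^{-1})^{\mathsf T}(e_i/\rho_i)$,
so
\begin{equation}\label{basis}
\|b_i\|\le\kappa\rho_i,\qquad \|b_i^*\|\le\kappa/\rho_i .
\end{equation}

\begin{proof}[Proof of Corollary~\ref{c1}]
The statement is invariant under linear changes of coordinates. By John's
theorem, we may assume that $K$ contains the unit ball and is contained in the
ball of radius $\sqrt n$. Take the basis above and put
$N_i=1/(\kappa\sqrt n\,\rho_i)$. If $x=\sum_i z_ib_i\in P_t$, then
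\[
\|x\|\le\kappa\Big(\sum_i z_i^2\rho_i^2\Big)^{1/2}\le t,
\]
so $x\in tK$. Conversely, if $x=\sum_i z_ib_i\in tK\cap L$, then \eqref{basis}
gives
\[
|z_i|=|\langle x,b_i^*\rangle|\le \frac{t\sqrt n\,\kappa}{\rho_i}
=\kappa^2n\,tN_i .
\]
Hence $x\in P_{\kappa^2nt}$, and $\kappa^2n=c^2n^{123}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c2}]
The bound $S(L)\le\kappa^2$ follows from \eqref{basis}. Since
$\lambda_i(R)=\rho_i$, we have $\kappa^{-1}\le\lambda_i(L)/\rho_i\le\kappa$.
Choose $T'\colon R'\to L'$, $e_i'$, and $\rho_i'$ in the same way for $L'$. The
isomorphism $\Delta\colon R\to R'$ defined by $\rho_ie_i\mapsto\rho_i'e_i'$
satisfies
\[
\|\Delta\|=\max_i\frac{\rho_i'}{\rho_i}\le\kappa^2\mathcal M(L,L'),\qquad
\|\Delta^{-1}\|\le\kappa^2\mathcal M(L',L).
\]
The isomorphism $T'\Delta T^{-1}\colon L\to L'$ therefore shows that
$\mathcal D(L,L')\le\kappa^8\mathcal M(L,L')\mathcal M(L',L)$.
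\end{proof}

\begin{Remark}\label{lower}
By the Conway--Thompson theorem (see \cite[Chapter~II]{MH}), there is a constant
$c_1>0$ such that for every $n$ some self-dual lattice $L$ of rank $n$ has
$\lambda_1(L)^2\ge c_1n$. This gives the known lower bound $S(L)\ge c_1n$.

The same lattice shows that $\tau_n\ge c_1n^{3/2}/4$. Indeed, let $\tau>\tau_n$
and $\mu=\mu(L)$, and let $K$ be the ball of radius $r=\max\{4\mu,2\tau\}$.
Choose a progression with $P_1\subset K\cap L\subset P_\tau$. A lattice point
nearest to $(r-\mu)b_i^*/\|b_i^*\|$ lies in $K$, and its $i$-th coordinate is at
least $(r-2\mu)\|b_i^*\|$. Since $\|b_i^*\|\ge1$, we get
$N_i\ge r\|b_i^*\|/(2\tau)\ge1$, and hence
$\lfloor N_i\rfloor\ge r\|b_i^*\|/(4\tau)$. On the other hand, all the points
$\sum_i\pm\lfloor N_i\rfloor b_i$ lie in $K$. Averaging their squared lengths
over the signs gives $\sum_i\lfloor N_i\rfloor^2\|b_i\|^2\le r^2$. Therefore
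\[
16\tau^2\ge\sum_{i=1}^n\|b_i\|^2\|b_i^*\|^2\ge c_1^2n^3 .
\]
Together with Corollary~\ref{c1}, this shows that $\tau_n=n^{\Theta(1)}$.
\end{Remark}

\end{document}
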